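# NILPOTENCY OF THE FUNDAMENTAL GROUP OF SPECIAL QUASI-PROJECTIVE MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Summary:** Cadorel, Deng and Yamanoi conjectured that the fundamental group of a special quasi-projective manifold is virtually nilpotent, and proved this for its linear quotients. We prove it for the whole group, with nilpotency class at most 2, up to dimension 3. In higher dimension we prove it under the log abundance conjecture. Without abundance, and in every dimension, we obtain the same conclusion for the orbifold fundamental group of any log canonical Calabi–Yau pair. The main new point is a Lefschetz theorem: on such a pair, the loops lying near a single log canonical place generate a subgroup of finite index. This theorem rests on refereed results only. The applications also use two theorems from preprints of 2026, among them the abelianity theorem for special compact manifolds.

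## Introduction

Let $U=X-D$ be the complement of a simple normal crossing divisor in a connected complex projective manifold. One calls $U$ *special* if no line bundle contained in $\Omega^p_X(\log D)$, $p>0$, has Iitaka dimension $p$ (see [Ca 04], [Ca 11] and §1).

Campana conjectured that $\pi_1(U)$ is then virtually abelian. For $D=0$, this was proved in dimension 3 in [C-C 14], and a proof in all dimensions has been announced by OpenAI [OAI 26a]. For $D\neq0$ it fails: a $\mathbb C^*$-bundle of non-zero degree over an elliptic curve is special, and its fundamental group is a Heisenberg group. Two conjectures take this example into account.

**A.** The fundamental group of a special quasi-projective manifold is virtually nilpotent ([CDY 22]; see [De 26, Conjecture 5.6]). This is known for its complex linear quotients [CDY 22]. For these, Cao, Deng, Hacon and Păun announced that the class is at most 2, and [OAI 26b] gives an independent proof.

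**B.** The orbifold fundamental group of a log canonical Calabi–Yau pair of dimension $n$ has a normal solvable subgroup of rank at most $2n$, whose index is bounded in terms of $n$. This is conjectured in [GLM 23], and proved there for $n=2$.

We prove Conjecture A in dimension at most 3, and deduce it from log abundance in every dimension. In dimension at least 4 the general case therefore remains conditional here. We prove Conjecture B in every dimension, with "nilpotent of class at most 2" in place of "solvable", except that we only show the index to be finite. The statements are 1.1 and 1.2 below.

The method is as follows. Let $\gamma_i$ be small loops around the components $D_i$ of $D$. The quotient of $\pi_1(U)$ by the relations $\gamma_i^m=1$ is also a quotient of the fundamental group of a special *compact* manifold, fibred over $X$ with multiple fibres along $D$ (§3). It is thus virtually abelian. If suitable powers of the $\gamma_i$ were central in a subgroup of finite index, we would be done.

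These quotients alone may, however, lose almost all of the group. For a moduli space of abelian varieties of dimension at least 2 with level structure, they are all finite. Moreover $\pi_1(U)$ is not known in advance to be residually finite. Centrality has to come from geometry.

Now $\gamma_i$ is central in the fundamental group of a punctured tube around $D_i$. We show in §4 that, on a Calabi–Yau pair, the image of this group has finite index. Nori's theorem [No 83] gives such a conclusion when the normal bundle is positive, but here it may be negative, as for a triangle of lines on a cubic surface. As in [K-X 16], we first use the minimal model program to make the whole boundary support a big and semiample divisor. Adjunction and induction then show that the groups of all the tubes, and all their conjugates, are commensurable. Two applications of Braun's finiteness theorem [Br 21] turn commensurability into finite index. In §5, a special manifold is reduced to Calabi–Yau pairs by successive fibrations, following the strategy of [Ca 11].

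**Contents.** 1. Special manifolds. 2. Ramified representations. 3. Finite multiplicities. 4. Infinite multiplicities. 5. Nilpotency.

## 1. Special manifolds

### 1.1 Definitions

A *pair* $(X,B)$ consists of a normal complex projective variety and an effective $\mathbb Q$-divisor, with $K_X+B$ being $\mathbb Q$-Cartier. For the terms klt, plt, dlt, lc, and for the different, see [Ko 13]. The pair is *smooth* if $X$ is smooth and $B$ has simple normal crossing support and coefficients at most 1. It is *Calabi–Yau* if it is lc and $K_X+B\sim_{\mathbb Q}0$. An *lc place* is a prime divisor over $X$ of log discrepancy zero.

Write $B=\sum b_iB_i$, and let $m_i\in\{1,2,\dots,\infty\}$ be maximal with $1-1/m_i\le b_i$. The *orbifold fundamental group* $\pi_1(X_{\rm reg},B)$ is the quotient of $\pi_1(X_{\rm reg}-\operatorname{Supp}B)$ by the relations $\gamma_i^{m_i}=1$, for $m_i<\infty$. Here $\gamma_i$ is a *meridian* of $B_i$, that is, a small loop around a general point of $B_i$. The divisor $B$ is *standard* if $b_i=1-1/m_i$ for all $i$.

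Let $(X,\Delta)$ be a smooth pair, and $L\subset\Omega^p_X$ a subsheaf of rank one, $p>0$. Near a general point of a prime divisor $t=0$ of coefficient $\delta\geq0$ in $\Delta$, use the frame $t^{-\delta}dt,dz_2,\dots,dz_n$. A rational section of $L^{\otimes k}$ is *$\Delta$-regular* if its coefficients in these frames are bounded, for every prime divisor. When $\delta=1-1/m$, this means that it becomes holomorphic after the substitution $t=\tau^m$.

We call $L$ a *Bogomolov sheaf* if, for some $k$, the $\Delta$-regular sections define a rational map with image of dimension $p$, which is the largest possible value. The pair is *special* if it has no Bogomolov sheaf. We need four properties, the first of which is immediate.

**S1.** If $(X,\Delta)$ is special and $0\le\Delta'\le\Delta$, then $(X,\Delta')$ is special.

**S2.** A smooth pair with $\kappa(K_X+\Delta)=0$ is special [Ca 11].

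**S3.** Let $\varphi:Y\to X$ be a fibration of projective manifolds with special general fibres. If $Y$ is not special, it has a Bogomolov sheaf which is generically the pull-back of a subsheaf of $\Omega^p_X$. Indeed, a fibration of general type on $Y$ factors through $\varphi$ [Ca 04, 2.7, 2.26, 2.27].

**S4.** The Albanese map of a special projective manifold is surjective [Ca 04, §5].

### 1.2 Results used

**R1** ([Br 21, Theorems 1 and 2]). Let $(X,\Theta)$ be klt, and let $\Delta\le\Theta$ be standard.

1. If $-(K_X+\Theta)$ is nef and big, then $\pi_1(X_{\rm reg},\Delta)$ is finite.
2. Every point of $X$ has an analytic neighbourhood $\Omega$ with $\pi_1(\Omega_{\rm reg},\Delta)$ finite.

**R2** ([F-L 81, Theorem 1.1]). Let $V$ be smooth, connected and quasi-projective, and let $V\to\mathbb P^N$ be a morphism whose image has dimension at least 2. The preimage $V'$ of a general hyperplane is connected, and $\pi_1(V')\to\pi_1(V)$ is surjective.

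**R3** ([BCHM 10, 1.3.3], [Ko 13, §1.4]). An lc pair has a crepant $\mathbb Q$-factorial dlt modification whose exceptional divisors all have coefficient 1. Any given lc place can be made to appear on it. If $(X,\Delta)$ is $\mathbb Q$-factorial dlt and $K_X+\Delta$ is not pseudo-effective, some $(K_X+\Delta)$-minimal model program ends with a Mori fibre space.

**R4** ([OAI 26a]). A special projective manifold has virtually abelian fundamental group.

**R5** ([CDY 22], and [OAI 26b] for the class). If $U$ is a special quasi-projective manifold, the image of any homomorphism $\pi_1(U)\to GL_N(\mathbb C)$ is virtually nilpotent of class at most 2.

The results R4 and R5 are taken as stated from the preprints cited. They play no part in §4.

We denote by $(\mathrm{Ab}_n)$ the log abundance conjecture in the following form: *every smooth pair of dimension at most $n$ with $K_X+\Delta$ pseudo-effective has a log minimal model whose log canonical divisor is semiample.* It is a theorem for $n\le3$ [KMM 94]. Its conclusion holds in every dimension when the numerical dimension $\kappa_\sigma(K_X+\Delta)$ is zero [Go 11].

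### 1.3 Statements

**Theorem 1.1.** *Let $U=\bar U-D$ be a special quasi-projective manifold of dimension $n$. Then $\pi_1(U)$ is virtually nilpotent of class at most 2 in each of the following cases:*

1. *$n\le3$.*
2. *Every line bundle $L\subset\Omega^p_{\bar U}(\log D)$, $p>0$, satisfies $\kappa_\sigma(L)\le0$.*
3. *$(\mathrm{Ab}_n)$ holds.*

**Theorem 1.2.** *Let $(X,B)$ be a Calabi–Yau pair of dimension $n$. Let $c$ be the least dimension of an lc centre of a dlt modification, with $c=n$ if the pair is klt. Then $\pi_1(X_{\rm reg},B)$ is virtually nilpotent of class at most 2, and its Hirsch length is at most $n+c\le 2n$.*

The Heisenberg example shows that class 2 occurs. The product of $(\mathbb C^*)^{n-c}$ with an abelian variety of dimension $c$ has Hirsch length $n+c$.

## 2. Ramified representations

It is convenient to fix the group and let the birational model vary.

**Definition 2.1.** A *representation* of a projective variety $X$ is a surjective homomorphism $\rho:\pi_1(V)\to G$, where $V\subset X$ is a smooth dense Zariski open set and $G$ is any group. We call $G$ the *group of $\rho$*.

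The group $G$ is finitely generated. It does not change when $V$ is shrunk, so $\rho$ is also a representation of every birational model of $X$. We write $\tilde V\to V$ for the associated connected Galois covering.

Let $E$ be a prime divisor on a normal model, and remove it from $V$. Over a dense Zariski open set $E^\circ\subset E$, the model and $E$ are smooth, and $E^\circ$ has a punctured tubular neighbourhood $T_E\subset V$. It is an oriented bundle of punctured discs over $E^\circ$, so the meridian is central in $\pi_1(T_E)$. We attach to $E$ the following objects, which up to conjugation depend neither on $E^\circ$ nor on the model:

- the image $\gamma_E\in G$ of the meridian, and its order $m(E)\le\infty$;
- the *decomposition group* $H_E:=\rho(\pi_1(T_E))$, in which $\gamma_E$ is central;
- the *residual representation* $\rho_E:\pi_1(E^\circ)\to H_E/\langle\gamma_E\rangle$, which is a representation of $E$.

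The connected components of the preimage of $T_E$ in $\tilde V$ are the *branches* along $E$. The group $G$ permutes them transitively, and their stabilisers are the conjugates of $H_E$.

On a normal model $X$, put
$$\Delta_\rho:=\sum_{E\subset X}\Big(1-\frac1{m(E)}\Big)E .$$
The sum is finite, and $\rho$ factors through $\pi_1(X_{\rm reg},\Delta_\rho)$. We say that $\rho$ is *bounded by $B$* if $\Delta_\rho\le B$. For instance, $\pi_1(X_{\rm reg},B)$ is the group of a representation bounded by $B$.

Boundedness is checked on one prime divisor at a time. It is therefore preserved by quotients of $G$, by birational contractions, and by the extraction of divisors with coefficient 1.

**Lemma 2.2.** *Let $f:X\to Z$ be a surjective morphism of normal projective varieties with connected fibres. Let $F$ be a general fibre, and $G_F$ the image of $\pi_1(V\cap F)$ in $G$.*

1. *$G_F$ is normal, and $G/G_F$ is the group of a representation of $Z$.*
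2. *If $\rho$ is bounded by $B$, its restriction to $F$ is bounded by $B|_F$.*
3. *Let $E\subset X$ be a prime divisor dominating $Z$, and $E'$ a component of $E\cap F$. If $H_{E'}$ has finite index in $G_F$, then $H_E$ has finite index in $G$.*

**Proof:** After shrinking, $V$ is a topological fibre bundle with connected fibres over a smooth open set $Z^\circ\subset Z$. The homotopy sequence gives 1.

A general fibre meets each horizontal prime divisor transversally at general points of the intersection. So the meridians in $F$ are meridians in $X$, which gives 2.

For the same reason, $H_E\cap G_F$ contains a conjugate of $H_{E'}$, and so has finite index in $G_F$. The image of $H_E$ in $G/G_F$ is the image of $\pi_1(E^\circ)$. It has finite index, because a dominant morphism of smooth varieties, such as $E^\circ\to Z^\circ$, has image of finite index on fundamental groups. This gives 3. ∎

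## 3. Finite multiplicities

**Proposition 3.1.** *Let $(X,\Delta)$ be a special smooth pair, with $\Delta=\sum(1-1/m_i)D_i$ and $2\le m_i<\infty$. Then $\pi_1(X,\Delta)$ is a quotient of the fundamental group of a special projective manifold. By R4, it is virtually abelian.*

For a fourfold with one smooth divisor of multiplicity 2, this reduction is carried out in [OAI 26c]. We use the construction of Bogomolov and Tschinkel [B-T 04], which pulls back an elliptic surface with a multiple fibre by a pencil. The divisibility of contact orders which it forces is observed in [C-P 07, §4.1]. The base points of a single pencil can kill the meridian, so we take several pencils with no common base point.

### 3.1 The construction

Let $n=\dim X$. We choose the following data.

**C1.** For each $i$, a relatively minimal projective elliptic surface $S_i\to\mathbb P^1$ whose only multiple fibre lies over $0$ and is $m_i$ times a smooth curve. A Halphen surface of index $m_i$ will do.

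**C2.** An ample divisor $A$ with a non-zero section $h$, such that each $D_i+m_iA$ is very ample. Let $s_i$ be an equation of $D_i$.

**C3.** General sections $a_{i0},\dots,a_{in}$ of $\mathcal O(D_i+m_iA)$. They have no common zero, and their divisors have no component in common with that of $s_ih$. Put
$$f_{ij}:=s_i\,h^{m_i}/a_{ij}.$$

Over a dense open subset of $X$, the pull-backs of the $S_i$ by the $f_{ij}$ are smooth families of curves of genus one. Let $Y^\circ$ be the fibre product of all these families. Let $Y$ be a smooth projective compactification of $Y^\circ$ on which the projection $\varphi:Y\to X$ and all the projections to the $S_i$ are morphisms.

**Lemma 3.2.** *The group $\pi_1(X,\Delta)$ is a quotient of $\pi_1(Y)$.*

**Proof:** Let $P\subset Y$ be a prime divisor with $\varphi(P)\subset D_i$. Choose $j$ such that $a_{ij}$ does not vanish identically on $\varphi(P)$. Then
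$$\operatorname{ord}_Pf_{ij}=\operatorname{ord}_Ps_i+m_i\operatorname{ord}_Ph>0 .$$
The zero divisor of $f_{ij}$ on $Y$ is the pull-back of the multiple fibre of $S_i$, so the left side is divisible by $m_i$. Hence $m_i$ divides $\operatorname{ord}_Ps_i$.

Put $V=X-\bigcup D_i$. The map $\pi_1(\varphi^{-1}V)\to\pi_1(X,\Delta)$ is surjective, since $\varphi$ has connected fibres. It sends the meridian of $P$ to $\prod_i\gamma_i^{\operatorname{ord}_Ps_i}$, where the $\gamma_i$ are commuting local meridians. This element is trivial, so the map factors through $\pi_1(Y)$. ∎

### 3.2 The total space is special

**Lemma 3.3.** *Let $P\subset X$ be a prime divisor of coefficient $1-1/m$ in $\Delta$, $m\ge1$. Let $(t,z)$ be coordinates at a general point of $P$, with $P=\{t=0\}$. Then the germ $(\tau,z)\mapsto(\tau^m,z)$ lifts to a meromorphic map to $Y$.*

**Proof:** It suffices to lift each germ $f_{ij}(\tau^m,z)$ to $S_i$.

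Suppose that its value at the origin is not $0$. The corresponding fibre is not multiple, so by Kodaira's classification it has a component of multiplicity one. Thus $S_i\to\mathbb P^1$ has a local section there.

Suppose that the value is $0$. Then $P$ is a zero of $f_{ij}$, and by C3 the germ is an $m_i$-th power. The map $u\mapsto u^{m_i}$ lifts to $S_i$, as a disc transverse to the reduced fibre over $0$. ∎

**Proof of 3.1:** The general fibres of $\varphi$ have Kodaira dimension zero, so they are special. Suppose that $Y$ is not special. By S3 it has a Bogomolov sheaf $L_Y\subset\Omega^p_Y$, generically equal to $\varphi^*L$ for some $L\subset\Omega_X^p$.

Let $\sigma$ be a holomorphic tensor on $Y$ lying generically in $L_Y^{\otimes k}$. Over a dense open subset of $X$ it is a holomorphic section of $\varphi^*L^{\otimes k}$. The fibres being compact and connected, $\sigma=\varphi^*\sigma_0$ for a rational section $\sigma_0$ of $L^{\otimes k}$.

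The pull-back of a holomorphic tensor by a meromorphic map from a manifold is holomorphic. By 3.3, $\sigma_0$ is therefore $\Delta$-regular. So $L$ is a Bogomolov sheaf on $(X,\Delta)$, a contradiction. Hence $Y$ is special, and 3.2 concludes the proof. ∎

## 4. Infinite multiplicities

### 4.1 Objective

**Theorem 4.1.** *Let $(X,B)$ be a Calabi–Yau pair, and $\rho$ a representation bounded by $B$, with group $G$. For every lc place $E$, the decomposition group $H_E$ has finite index in $G$. In particular, $\gamma_E$ has finitely many conjugates.*

### 4.2 Adjunction for representations

Suppose here that $(X,B)$ is $\mathbb Q$-factorial and dlt, of dimension $n\ge2$, and that $\rho$ is bounded by $B$. Put
$$\Gamma:=\max(\lfloor B\rfloor,\Delta_\rho)\le B,\qquad V:=X_{\rm reg}-\operatorname{Supp}\Gamma .$$
The pair $(X,\Gamma)$ is dlt, and all non-zero coefficients of $\Gamma$ are at least $1/2$.

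Let $D$ be a component of $\lfloor B\rfloor$. It is normal. At a general point of a prime divisor $P\subset D$, the pair $(X,\Gamma)$ has one of two analytic forms, in which $D=\{y=0\}$ and $P=\{x=y=0\}$.

**L1.** $X$ is smooth and $\Gamma=\{y=0\}+\{x=0\}$. The two branches belong to distinct components of $\lfloor B\rfloor$.

**L2.** $X=(\mathbb C^2/\mu_r)\times\mathbb C^{n-2}$, where $\mu_r$ acts diagonally, and freely outside the origin. Moreover $\Gamma=\{y=0\}+(1-1/m)\{x=0\}$, with $1\le r,m<\infty$.

This is the classical description of dlt pairs in codimension two [Ko 13, §3.3]. We recall why L2 holds when $P$ lies on no other component of $\lfloor B\rfloor$. The pair is then plt near a general point of $P$, and $X$ is there a quotient of a manifold by a finite group without reflections. Upstairs, the preimage of $D$ is smooth at this point, and the rest of the boundary cuts on it a divisor of coefficient less than 1. There is thus at most one further branch, and it is transverse. The group preserves the branches, so it acts diagonally. Having no reflections, it is cyclic.

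**Lemma 4.2.** *The residual representation $\rho_D$ is bounded by $\operatorname{Diff}_D(B-D)$.*

**Proof:** We have $\operatorname{Diff}_D(B-D)\ge\operatorname{Diff}_D(\Gamma-D)$. In case L1 the coefficient of $P$ in the latter is 1, and there is nothing to check.

In case L2 this coefficient is $1-1/(rm)$. Consider the loop $\theta\mapsto(\varepsilon e^{i\theta},y_0)$, for $0\le\theta\le2\pi$ and $0<|y_0|\ll\varepsilon$. It lies in $T_D$ and projects to $r$ times the meridian of $P$ in $D$. It is also a meridian of $\{x=0\}$, so $\rho$ kills its $m$-th power. The order of $\rho_D$ along $P$ therefore divides $rm$. ∎

### 4.3 Proof of Theorem 4.1

We argue by induction on $n=\dim X$.

If $n=1$, then $X=\mathbb P^1$ and $\deg(B-E)=1$. If $\rho$ ramifies at no more than one point other than $E$, then $\gamma_E$ generates $G$. Otherwise there are exactly two such points, both of order 2. Then $G$ is generated by two involutions with product $\gamma_E^{-1}$, and $\langle\gamma_E\rangle$ has index at most 2.

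Let now $n\ge2$.

**First step: reduction to a boundary supporting a big divisor.**

By R3 we may assume that $(X,B)$ is $\mathbb Q$-factorial dlt and that $E\subset\lfloor B\rfloor$. The divisor $K_X+B-E\sim_{\mathbb Q}-E$ is not pseudo-effective. Its minimal model program ends with a Mori fibre space $X'\to Z$. Each extremal ray used is positive on $E$, so $E$ is not contracted and its image is ample over $Z$.

Let $B'$ be the image of $B$. The pair $(X',B')$ is Calabi–Yau, the pair $(X',B'-E)$ is dlt, and $B'$ bounds $\rho$.

If $\dim Z>0$, the general fibre is a Calabi–Yau pair of smaller dimension, on which $E$ cuts divisors of coefficient 1. The induction hypothesis and Lemma 2.2 then prove the theorem.

If $Z$ is a point, $X'$ is $\mathbb Q$-factorial of Picard number one, and $\lfloor B'\rfloor$ is ample. This divisor contains every lc centre of $(X',B')$, since the pair is dlt away from $E$. Take a dlt modification as in R3, and let $M$ be the pull-back of $\lfloor B'\rfloor$. We are reduced to the following situation.

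**Hypotheses 4.3.** The Calabi–Yau pair $(X,B)$ is $\mathbb Q$-factorial dlt, and $E$ is a component of $\lfloor B\rfloor=\sum D_i$. There is an effective, big and semiample $\mathbb Q$-divisor $M$ whose support is $\lfloor B\rfloor$.

**Lemma 4.4.** *Under 4.3, a normal subgroup $N\subset G$ containing a positive power of each $\gamma_{D_i}$ has finite index.*

**Proof:** Let $\rho'$ be the representation with group $G/N$. We have $\Delta_{\rho'}\le B$, and its coefficients are less than 1. For small rational $\varepsilon>0$, the divisor $\Theta=B-\varepsilon M$ satisfies $\Theta\ge\Delta_{\rho'}$, and $(X,\Theta)$ is klt. Moreover $-(K_X+\Theta)\sim_{\mathbb Q}\varepsilon M$ is nef and big. Apply R1.1. ∎

**Second step: the decomposition groups are commensurable.**

Two subgroups are *commensurable* if their intersection has finite index in both. This is an equivalence relation. We keep the notation $\Gamma$, $V$ of §4.2.

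**Lemma 4.5.** *Under 4.3, the stabilisers of all branches along all the $D_i$ are commensurable.*

**Proof:** Let $W$ be a component of $D_i\cap D_j$, $i\ne j$. Along a dense open set $W^\circ$ the pair has the form L1. Removing $D_i\cup D_j$ from a tubular neighbourhood of $W^\circ$ gives an open set $T_W\subset V$, fibred over $W^\circ$ in products of two punctured discs.

The set $T_W\cap T_{D_i}$ is connected, and its fundamental group surjects onto $\pi_1(T_W)$. The same holds for $j$. So each component of the preimage of $T_W$ in $\tilde V$ meets exactly one branch along $D_i$ and exactly one along $D_j$. We call two such branches *adjacent*.

*(a) Adjacent branches have commensurable stabilisers.*

Let $H_i$ and $H_j$ be these stabilisers, and $H_W$ the stabiliser of the component above $T_W$. By the uniqueness just noted, $H_W\subset H_i\cap H_j$. The group $H_W$ contains the central meridian $\gamma_{D_i}$ of $H_i$. Its image in $H_i/\langle\gamma_{D_i}\rangle$ is the decomposition group of $W$ for $\rho_{D_i}$.

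The pair $(D_i,\operatorname{Diff}_{D_i}(B-D_i))$ is Calabi–Yau of dimension $n-1$. Its boundary bounds $\rho_{D_i}$ by 4.2, and contains $W$ with coefficient 1. By induction, $H_W$ has finite index in $H_i$. By symmetry, it has finite index in $H_j$.

*(b) Any two branches are joined by a chain of adjacent branches.*

Take for $D_i^\circ$ the set of points of $D_i$ at which both $X$ and $\operatorname{Supp}\Gamma$ are smooth. Let $S\subset X$ be the surface cut out by $n-2$ general very ample divisors, and put $C=S\cap\lfloor B\rfloor$. This curve meets every $D_i^\circ$. It has only finitely many points $y_1,\dots,y_s$ outside $\bigcup D_i^\circ$, and at each of them the pair has the form L1 or L2.

Choose small disjoint neighbourhoods $\Omega_k$ of the $y_k$ in $X$, which are images of polydiscs in these local models. Choose the tubes $T_{D_i}$ pairwise disjoint. We require that $T_{D_i}$ miss $\Omega_k$ if $y_k\notin D_i$, and that otherwise it be given in $\Omega_k$ by $0<|y|<\eta$, for a small positive function $\eta$ on $D_i^\circ$.

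If $y_k\in D_i$, the local models show that $T_{D_i}\cap\Omega_k$ is connected, and that its fundamental group surjects onto $\pi_1(\Omega_k\cap V)$. Hence a component of the preimage of $\Omega_k\cap V$ meets exactly one branch in case L2. In case L1 it meets exactly two branches, and these are adjacent.

For $\ell$ sufficiently divisible, the linear system $|\ell M|_S|$ has no base point and defines a generically finite morphism. It has a member with support $C$. Let $C'$ be a general member close to that one. Then $C'\cap V$ meets every $T_{D_i}$, and
$$C'\cap V\subset\bigcup_iT_{D_i}\cup\bigcup_k(\Omega_k\cap V).$$

By R2, applied $n-1$ times, $C'\cap V$ is connected and its fundamental group surjects onto $\pi_1(V)$. Its preimage in $\tilde V$ is therefore connected. Being invariant under $G$, it meets every branch. It is covered by the branches and by the components above the $\Omega_k\cap V$. A path in it can pass from one branch to another only through a component above a point of type L1. This proves (b), and the lemma. ∎

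**Third step: from commensurability to finite index.**

Put $H=H_E$. Let $G'$ be the set of elements of $G$ which centralise some subgroup of finite index of $H$. It is a subgroup. By 4.5, its definition is unchanged if $H$ is replaced by a conjugate of any $H_{D_i}$. It follows that $G'$ is normal and contains every $\gamma_{D_i}$.

By 4.4, $G'$ has finite index in $G$, so it is finitely generated. Each of its generators centralises a subgroup of finite index of $H$. Intersecting these subgroups, we obtain $H'\subset H$, of finite index, centralised by all of $G'$.

The subgroup $H'$ thus has finitely many conjugates in $G$. By 4.5 they are all commensurable with $H$. Their intersection $N$ is normal in $G$ and has finite index in $H$.

In particular $N$ is commensurable with each $H_{D_i}$, and so contains a positive power of each $\gamma_{D_i}$. By 4.4 again, $N$ has finite index in $G$. Since $N\subset H_E$, Theorem 4.1 is proved. ∎

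**Remark 4.6.** Under 4.3, the group $N\cap G'$ is abelian of finite index. So $G$ is virtually abelian in this case, independently of R4 and R5.

## 5. Nilpotency

### 5.1 Calabi–Yau pairs

Theorem 1.2 is a particular case of the following statement.

**Theorem 5.1.** *Let $(X,B)$, $n$ and $c$ be as in 1.2. Let $G$ be the group of a representation $\rho$ bounded by $B$. Then $G$ is virtually nilpotent of class at most 2, and its Hirsch length is at most $n+c$.*

**Proof:** We may assume that $(X,B)$ is $\mathbb Q$-factorial dlt. Write $\lfloor B\rfloor=\sum D_i$.

*Suppose first that all the $\gamma_{D_i}$ have finite order.* Then $(X,\Delta_\rho)$ is klt. The meridian of any divisor over $X$ is a loop in an arbitrarily small neighbourhood of a point of $X$. By R1.2, its image in $G$ has finite order.

Take a log resolution $X'\to X$ of $(X,B)$. Let $B'$ be the strict transform of $B$ plus the reduced exceptional divisor. Then $K_{X'}+B'$ is $\mathbb Q$-linearly equivalent to an effective exceptional divisor, so $\kappa(K_{X'}+B')=0$. On $X'$ we have $\Delta_\rho\le B'$. By S2 and S1, the pair $(X',\Delta_\rho)$ is special. Its multiplicities are finite, so $G$ is virtually abelian by 3.1.

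*In general,* the centraliser of each $\gamma_{D_i}$ has finite index, by 4.1. Let $G_0$ be a normal subgroup of finite index contained in all these centralisers, and let $A$ be its centre. Then $A$ is normal in $G$, and it contains every power of $\gamma_{D_i}$ which lies in $G_0$. By the first case, $G/A$ is virtually abelian. As $A$ is central in $G_0$, the group $G$ is virtually nilpotent of class at most 2.

*It remains to bound the Hirsch length.* We use induction on $n-c$.

If $c<n$, choose a component $D_i$ containing an lc centre of dimension $c$. By 4.2 and induction, $H_{D_i}/\langle\gamma_{D_i}\rangle$ has Hirsch length at most $n-1+c$. By 4.1, that of $G$ is at most $n+c$.

If $c=n$, the pair is klt, and $G$ has a normal subgroup $\mathbb Z^b$ of finite index. Let $X_1\to X$ be the corresponding finite normal cover. Its ramification index along a prime divisor $E$ is at most $m(E)$. So the crepant pull-back of $B$ is effective, and makes $X_1$ a Calabi–Yau pair. As above, a resolution $X_1'$ is special.

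All meridians on $X_1'$ have finite order in $\mathbb Z^b$, so they are trivial there. Hence $\mathbb Z^b$ is a quotient of $\pi_1(X_1')$, and $b\le2n$ by S4. ∎

### 5.2 Special manifolds

Let $U=\bar U-D$ be special. We say that a representation $\rho$ of a variety $X$ *comes from $U$* if there is a dominant rational map $g:U\dashrightarrow X$ such that $\rho\circ g_*$, defined on the fundamental group of a Zariski open subset of $U$, factors through $\pi_1(U)$.

**Lemma 5.2.** *Suppose that $\rho$ comes from $U$ and that $p=\dim X>0$. There is a model of $X$ on which $(X,\Delta_\rho)$ is a smooth pair and $K_X+\Delta_\rho$ is not big. In case 2 of Theorem 1.1, one has moreover $\kappa_\sigma(K_X+\Delta_\rho)\le0$.*

**Proof:** Only finitely many prime divisors of $\bar U$ have image of codimension at least 2 in a given model of $X$. Their valuations restrict to divisorial valuations of $\mathbb C(X)$. Pass to a higher smooth model on which these are divisors, and on which the complement of $V$ is a simple normal crossing divisor. Every prime divisor $P\subset\bar U$ now dominates either $X$ or a prime divisor $Q\subset X$.

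In the second case, $g$ is given at a general point of $P=\{t=0\}$ by $(t^e,z_2,\dots,z_p)$. Put $m=m(Q)$. For $k$ sufficiently divisible, a local generator of $\mathcal O(k(K_X+\Delta_\rho))$ pulls back to a unit times
$$\Big(t^{e/m}\,\frac{dt}{t}\wedge dz_2\wedge\dots\wedge dz_p\Big)^{\otimes k}.$$
This has at most logarithmic poles. If $P\not\subset D$, the meridian of $P$ is trivial in $\pi_1(U)$ and maps to $\gamma_Q^{\,e}$. So $m$ divides $e$, and the expression is holomorphic. Along the divisors $P$ which dominate $X$ there is no pole either.

Let $L\subset\Omega^p_{\bar U}(\log D)$ be the saturation of $g^*K_X$. We have shown that $g^*\mathcal O(k(K_X+\Delta_\rho))\subset L^{\otimes k}$ outside codimension 2. Hence
$$\kappa(K_X+\Delta_\rho)\le\kappa(L),\qquad \kappa_\sigma(K_X+\Delta_\rho)\le\kappa_\sigma(L).$$
Since $U$ is special, $\kappa(L)<p$. ∎

**Proposition 5.3.** *In each case of Theorem 1.1, the group $G$ of a representation coming from $U$ is virtually polycyclic.*

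**Proof:** We use induction on $\dim X$. The group is trivial if $\dim X=0$. Otherwise take the model given by 5.2. There are two cases.

1. $K_X+\Delta_\rho$ is not pseudo-effective. By R3 we reach a dlt pair $(X',\Delta')$ with a Mori fibration $X'\to Z$. On a general fibre $F$, the divisor $-(K_F+\Delta'|_F)$ is ample. Adding to $\Delta'|_F$ a general effective $\mathbb Q$-divisor in this class gives a Calabi–Yau pair.

2. $K_X+\Delta_\rho$ is pseudo-effective. There is a log minimal model $(X',\Delta')$ with $K_{X'}+\Delta'$ semiample. This follows from [KMM 94], from [Go 11], or from $(\mathrm{Ab}_n)$, according to the case of 1.1. The divisor is not big, so its Iitaka fibration $X'\to Z$ has $\dim Z<\dim X$. The general fibre $(F,\Delta'|_F)$ is a Calabi–Yau pair.

In both cases $\Delta'$ bounds $\rho$. By 2.2 and 5.1, the normal subgroup $G_F$ is finitely generated and virtually nilpotent.

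The quotient $G/G_F$ is the group of a representation of $Z$, which again comes from $U$. It is virtually polycyclic by induction. So is the extension $G$. ∎

**Proof of Theorem 1.1:** Apply 5.3 to the identity of $\pi_1(U)$. This group is virtually polycyclic, so it embeds in some $GL_N(\mathbb Z)$ by the theorem of Auslander and Swan [Se 83, Chapter 5]. By R5, it is virtually nilpotent of class at most 2. ∎
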